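# A sharp Painlevé theorem and endpoint distortion of Hausdorff measures for maps of exponentially integrable distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider planar mappings whose distortion $K$ satisfies $e^{pK}\in L^1$. We prove that a compact set of zero capacity for the kernel $\log^p(1/|x|)$ is removable for bounded mappings of this class, and that the kernel is optimal. In particular, polar sets are removable at the critical exponent $p=1$. We also obtain the endpoint estimates for the distortion of Hausdorff measures and of area, and prove a conjecture of Hirviniemi, Prause and Saksman. The removability theorem rests on a maximal inequality for the measure-dependent gauges that Tolsa used for quasiconformal maps.

## 1. Introduction

A map $f\in W^{1,1}_{\rm loc}$ has *finite distortion* if its Jacobian $J$ is locally integrable and $|Df|^2=KJ$ a.e. for a measurable function $1\le K<\infty$. Here $|\cdot|$ is the operator norm, and we set $K=1$ where $Df=0$.

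For $p>0$, let $\mathcal D(p,I)$ be the class of homeomorphisms $f:\mathbb C\to\mathbb C$ of finite distortion that are conformal outside $\overline{\mathbb D}$ and satisfy
$$f(z)=z+O(1/z)\ \text{ at }\infty,\qquad \int_{\mathbb D}e^{pK}\le I .$$
Locally, every mapping of finite distortion with $e^{pK}\in L^1_{\rm loc}$ is a holomorphic function of such a map, after a rescaling.

Put $\ell(r)=\log(e+1/r)$. We write $H^g$ for the Hausdorff measure with gauge $g$, and $\gamma$ for analytic capacity. For compact $E$, let
$$\operatorname{Cap}_p(E)^{-1}=\inf_\mu\iint \ell(|x-z|)^p\,d\mu(x)\,d\mu(z),$$
where $\mu$ ranges over the probability measures on $E$. Thus $\operatorname{Cap}_1(E)=0$ means that $E$ is polar.

Call $E$ *$p$-removable* if the following holds for every open $\Omega\supset E$. Each bounded mapping of finite distortion on $\Omega\setminus E$, with $e^{pK}$ integrable near $E$, extends to a mapping of finite distortion on $\Omega$.

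### Previous results

For quasiconformal maps the endpoint theory is known. Tolsa [To] proved the sharp distortion estimate for Hausdorff measures (see also [ACTUV]). Tolsa and Uriarte-Tuero [TU] found the sharp capacitary condition for removability. For exponentially integrable distortion, whose study goes back to David [Da], the results known to us stop short of the endpoint.

* **Area and regularity.** Astala, Gill, Rohde and Saksman [AGRS] proved $|f(X)|\lesssim\ell(|X|)^{-s}$ and $|Df|^2\log^{s-1}(e+|Df|)\in L^1_{\rm loc}$ for every $s<p$. Hirviniemi, Prause and Saksman [HPS] proved (1.1) below with exponent $1+3p+\varepsilon$ in place of $1+\varepsilon$, and (1.2) with exponent $4+\varepsilon$. They conjectured that $1+\varepsilon$ suffices in both.
* **Removability.** Painlevé-type theorems with non-sharp exponents go back to Astala, Iwaniec, Koskela and Martin [AIKM]; see also [FKZ]. For $p>1$, removability of polar sets follows from the $W^{1,2}$ regularity proved in [AGRS]. That regularity fails at $p=1$.
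* **Hausdorff measures.** Herron and Koskela [HK] studied the gauges $\rho^2\ell(\rho)^s$ for images of thin sets. If $\dim_HE<2$, then $f(E)$ is null for every $s<p$, by Koskela, Zapadinskaya and Zürcher [KZZ] and Rajala [Ra]. It can have positive measure when $s>p$ [HK]. Hitruhin [Hi] studied the expansion of sets of logarithmic size. His argument uses $K_{f^{-1}}\in L^q_{\rm loc}$ for $q<p$, and so works below the critical exponent.

### New results

In Theorems A–C, $f\in\mathcal D(p,I)$. Constants depend only on $p$, $I$, and the exponents $\alpha,\beta$ when these occur.

**Theorem A.** *For every compact $E\subset\overline{\mathbb D}$,*
$$\gamma(f(E))^2\le C\operatorname{Cap}_p(E).$$
*Every compact set with $\operatorname{Cap}_p(E)=0$ is $p$-removable. In particular, compact polar sets are $1$-removable.*

**Theorem B.**

(i) *Let $0<\alpha<2$ and $g_\alpha=\ell^{-p\alpha/(2-\alpha)}$. For every compact $E\subset\overline{\mathbb D}$,*
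$$H^\alpha(f(E))\le C\,H^{g_\alpha}(E)^{1-\alpha/2}.$$

(ii) *Let $\omega(\rho)=\rho^2\ell(\rho)^p$. If $E\subset\overline{\mathbb D}$ and $\dim_HE\le d<2$, then*
$$H^\omega(f(E))\le C\Big(\frac d{2-d}\Big)^p .$$

**Theorem C.** *For measurable $X\subset\mathbb D$ we have $|f(X)|\le C\,\ell(|X|)^{-p}$. Moreover, for every $\varepsilon>0$,*
$$\int_{\mathbb D}\frac{|Df|^2\log^{p-1}(e+|Df|)}{(\log\log(10+|Df|))^{1+\varepsilon}}<\infty, \tag{1.1}$$
*and, if $p=1$,*
$$\int_{\mathbb D}\frac{|Df|^2}{\log^{1+\varepsilon}(e+K)}<\infty. \tag{1.2}$$

By local factorization, (1.1) and (1.2) hold on compact subsets for all mappings with $e^{pK}\in L^1_{\rm loc}$. This proves both parts of the conjecture in [HPS].

**Theorem D (sharpness).** *For each $p>0$ there is $I=I(p)$ with the following properties.*

(i) *Let $0<\alpha<2$, and let $g$ be a gauge with $\liminf_{r\to0}g(r)/g_\alpha(r)=0$. There are $f\in\mathcal D(p,I)$ and a compact $E\subset\mathbb D$ with $H^g(E)=0$ and $H^\alpha(f(E))>0$. If $\alpha=1$, then also $\gamma(f(E))>0$, and $E$ is not $p$-removable.*

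(ii) *For $0<d<2$ there are $f\in\mathcal D(p,I)$ and a compact $E\subset\mathbb D$ with $\dim_HE\le d$ and $H^\omega(f(E))\ge c(p)\,(d/(2-d))^p$.*

A set with $H^{1/k}(E)=0$ has zero capacity for the decreasing kernel $k$. Hence the kernel $\ell^p$ in Theorem A cannot be replaced by any continuous decreasing $k$ with $\limsup_{r\to0}k/\ell^p=\infty$. Theorem A is a sharp sufficient condition in this sense; we do not claim a characterization of the removable sets.

### Method

The key idea of [To], which builds on [TU] and [ACTUV], is to let the gauge depend on a measure and on the point. For a nonzero finite measure $\nu$ and $0<\beta<2$, put
$$h(y,\rho)=\int\min\Big\{1,\frac{\rho^\beta}{|\zeta-y|^\beta}\Big\}\,d\nu(\zeta)=\beta\int_1^\infty\nu(B(y,s\rho))\,\frac{ds}{s^{1+\beta}}. \tag{1.3}$$
Up to constants this is the gauge of [To]. It dominates $\nu(\overline B(y,\rho))$, and $h(y,A\rho)\le A^\beta h(y,\rho)$ for $A\ge1$. An estimate that is uniform in $\nu$ then gives results on measures or on capacities, according to the choice of $\nu$. Our estimate is the following, where
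$$R(x,r)=\max_{|z-x|\le r}|f(z)-f(x)| .$$

**Theorem E.** *Let $f\in\mathcal D(p,I)$, and let $\nu$ be supported on $f(\overline{\mathbb D})$. For $x\in\overline{\mathbb D}$ put*
$$\Lambda(x)=\sup_{0<r\le2}\frac{R(x,r)^2\,\ell(r)^p}{h\big(f(x),R(x,r)\big)} .$$
*Then $\nu\{f(x):\Lambda(x)>\lambda\}\le C_0/\lambda$ for all $\lambda>0$, where $C_0=C_0(p,I,\beta)$.*

The quasiconformal proofs use quasisymmetry, which is not available here. The growth bound on $h$ replaces it: at the first scale where the quotient becomes large, the image of the disc must be roughly round. We then sum over these discs with a packing inequality. That inequality and Theorem C are derived from the quasiconvexity of the Burkholder–Šverák integrand, proved in the recent preprint [A+].

## 2. Preliminaries

We use the following results.

**(F1)** Maps $f\in\mathcal D(p,I)$ satisfy $|f(X)|=\int_XJ$ ([KKM]; [AIM, Ch. 20]). Also, a homeomorphism of $\mathbb C$ that is conformal outside $\overline B(0,R)$ and equals $z+O(1/z)$ at infinity maps $\overline B(0,R)$ into $\overline B(0,2R)$. This is the classical bound for the class $\Sigma$.

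**(F2)** ([Da]; [AGRS, Thm 1.2].) A Beltrami coefficient that vanishes outside $\mathbb D$ and has $\int_{\mathbb D}e^{pK}\le I$ is the coefficient of some $f\in\mathcal D(p,I)$. If $F$ solves the same equation on an open set and $|DF|^2/\log(e+|DF|)\in L^1_{\rm loc}$, then $F=G\circ f$ with $G$ holomorphic.

**(F3)** ([AGRS, Cor. 4.4].) Each $f\in\mathcal D(p,I)$ factors as $f=\phi\circ f_1$, where $\phi$ is $2$-quasiconformal and $f_1\in\mathcal D(2p,I')$, with $I'=I'(p,I)$.

**(F4)** ([TU, Thm 1.1] with $K=2$, in the Wolff-potential form given there.) Let $\phi:\mathbb C\to\mathbb C$ be $2$-quasiconformal and let $F$ be a compact subset of a disc $B$. There is a measure $\nu$ on $F$ with
$$\frac{\|\nu\|}{(\operatorname{diam}B)^{2/3}}\ge c\Big(\frac{\gamma(\phi(F))}{\operatorname{diam}\phi(B)}\Big)^{4/3},\qquad \int_0^\infty\nu(B(y,\rho))^{3/2}\frac{d\rho}{\rho^2}\le1\quad(y\in F).$$

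**(F5)** (A consequence of Melnikov's curvature theorem; see [TU, §1].) If a compact set $F$ carries $\nu\neq0$ with $\sup_{y\in F}\int_0^\infty\nu(B(y,\rho))^2\rho^{-3}d\rho<\infty$, then $\gamma(F)>0$.

**(F6)** ([A+, Thm 1].) Write a real $2\times2$ matrix as $Az=a_+z+a_-\bar z$, so that $|A|=|a_+|+|a_-|$. Let $L(A)=\det A$ if $|A|\le1$, and $L(A)=2|a_+|-1$ otherwise. Then $L$ is quasiconvex. In particular, $\int L(Du)\ge0$ for $u\in C_c^\infty(\mathbb C;\mathbb C)$. Since $L$ is Lipschitz, this extends to compactly supported $u\in W^{1,1}$.

Fix $f\in\mathcal D(p,I)$ and put $U=B(0,4)$. By (F1), $|f|\le 8$ on $U$ and $\int_UJ\lesssim1$. The inequality $ab\le e^a+b\log(1+b)$ gives
$$\frac{|Df|^2}{\log(e+|Df|)}\lesssim J+e^{pK}. \tag{2.1}$$
This pointwise bound holds for every mapping of finite distortion, so the integrability hypothesis in (F2) is automatic for such solutions. It also gives
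$$M\int_{U\cap\{|Df|>M/2\}}|Df|\lesssim\log M\qquad(M\ge e). \tag{2.2}$$

Let $x\in\overline{\mathbb D}$. Jensen's inequality gives
$$\int_{B(x,r)}K\lesssim r^2\log(1/r)\qquad(r\le1/2). \tag{2.3}$$
Summing over dyadic annuli, we get $\int_{r<|z-x|<1/2}K|z-x|^{-2}\lesssim\log^2(1/r)$.

Since $f$ is a homeomorphism, $R(x,r)\le\int_{\partial B(x,s)}|Df|$ for a.e. $s>r$. Integrate against $ds/s$ and apply Cauchy–Schwarz to $|Df|=\sqrt{KJ}$. This yields
$$R(x,r)\lesssim\frac{\log(1/r)}{\log(r'/r)}\,|f(B(x,r'))|^{1/2}\qquad(0<r<r'\le1/2). \tag{2.4}$$

Finally, put $\sigma(A)=|a_+|-|a_-|$ and
$$\Phi_M(A)=\det A-M^2L(A/M)=(|A|-M)_+\,(\sigma(A)-M).$$

**Lemma 2.1.** *Let $u\in W^{1,1}(\mathbb C;\mathbb C)$ have compact support. If $\det Du$ and $|Du|^2/\log(e+|Du|)$ are integrable, then $\int\Phi_M(Du)\le0$ for all $M>0$.*

*Proof.* By (F6), it suffices to show $\int\det Du\le0$. Applying (F6) to $\bar u/N$ gives
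$$\int_{|Du|\le N}\det Du\le 2N\int_{|Du|>N}|Du|.$$
By Fubini's theorem, the right side is integrable on $(e,\infty)$ against the infinite measure $dN/(N\log N)$. Hence it tends to zero along some sequence $N\to\infty$. ∎

## 3. A monotonicity formula and Theorem C

For measurable $w:\mathbb C\to[0,1]$ vanishing outside $U$, define
$$\mathcal E_w(t)=\int\frac{(w|Df|-e^{t/2})_+^2}{K}.$$
Then $\mathcal E_w(t)\le\int_UJ\lesssim1$. The integrand increases with $w$, and it is at least $J/4$ where $w=1$ and $|Df|^2\ge4e^t$.

Put $\Psi(t)=(1+\sqrt t)^{2p}$. The next lemma is a level-set estimate in the spirit of [FKZ], with the sharp constant supplied by (F6).

**Lemma 3.1.** *Let $s\ge4$. Suppose that a compactly supported $u\in W^{1,1}$ satisfies $Du=wDf+Y$ with $\|Y\|_\infty\le e^{(s-\sqrt s)/2}$. Then*
$$\Psi(t)\mathcal E_w(t)\le\Psi(s)\mathcal E_w(s)+C/s\qquad(t\ge s).$$

*Proof.* Let $t\ge s$, $M=e^{t/2}$ and $a=w|Df|$. Then $|Y|\le e^{-\sqrt t/2}M\le M/2$. Lemma 2.1 applies to $u$, by (2.1) and because $\det Du=w^2J+O(1+|Df|)$.

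Both factors of $\Phi_M$ are $1$-Lipschitz, and $\Phi_M$ vanishes on $\{|A|\le M\}$. Hence
$$|\Phi_M(Du)-\Phi_M(wDf)|\lesssim|Y|\,a\,\mathbf 1_{\{a>M/2\}}.$$
By Lemma 2.1 and (2.2), $\int\Phi_M(wDf)\le Cte^{-\sqrt t/2}$. Since $\sigma(wDf)=a/K$, this gives
$$\mathcal E_w(t)\le\int(a-M)_+\frac aK\le M\int(a-M)_++Cte^{-\sqrt t/2}. \tag{3.1}$$

Differentiation under the integral sign gives $\mathcal E_w'(t)=-M\int(a-M)_+/K$. Put $T=t+\sqrt t$. The set $\{pK\le T\}$ contributes at most $-(T/p)\mathcal E_w'(t)$ to $M\int(a-M)_+$.

On $Z=U\cap\{pK>T\}$ we have $pK\le Te^{-T}e^{pK}$. So $Z$ contributes at most
$$M\Big(\int_UJ\Big)^{1/2}\Big(\int_ZK\Big)^{1/2}\lesssim e^{t/2}(Te^{-T})^{1/2}\lesssim te^{-\sqrt t/2}.$$
Thus (3.1) becomes
$$\mathcal E_w+\frac Tp\,\mathcal E_w'\le Cte^{-\sqrt t/2}.$$
Multiplying by $\Psi'=p\Psi/T$, we obtain $(\Psi\mathcal E_w)'\le C\Psi e^{-\sqrt t/2}$. Integration finishes the proof. ∎

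Fix a $1$-Lipschitz function $\varphi$ with $\mathbf 1_{B(0,3)}\le\varphi\le\mathbf 1_U$. Apply the lemma with $u=\varphi f$, $w=\varphi$ and $s=9$. It gives $\mathcal E_\varphi(t)\lesssim t^{-p}$, and therefore
$$\int_{B(0,3)\cap\{|Df|^2>e^t\}}J\lesssim t^{-p}\qquad(t\ge1). \tag{3.2}$$

**Proof of Theorem C.** By (3.2), $|f(X)|\le e^t|X|+Ct^{-p}$. For $0<|X|\le e^{-2}$, take $t=\frac12\log(1/|X|)$. The other cases follow from (F1).

Next let $t=2^j$ with $j\ge0$, and let $X_j=\mathbb D\cap\{e^t<|Df|^2\le e^{2t}\}$. Splitting according to whether $pK\le3t$, we get
$$\int_{X_j}|Df|^2\le\frac{3t}p\int_{X_j}J+e^{2t}\,Ie^{-3t}\lesssim t^{1-p}.$$
So $X_j$ contributes $O((1+j)^{-1-\varepsilon})$ to (1.1), which is summable.

Now let $p=1$. The part of $X_j$ where $K\ge\sqrt t$ likewise contributes $O((1+j)^{-1-\varepsilon})$ to (1.2). The rest contributes at most $\sqrt t\int_{X_j}J\lesssim2^{-j/2}$. ∎

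## 4. A packing inequality

For $k\ge6$, the interval $(4^k,2\cdot4^k]$ contains at least $c2^k$ disjoint closed intervals of length $10\cdot2^k$. By (3.2), one of them has a midpoint $t_k$ such that
$$\int_{B(0,3)\cap\{|\log|Df|^2-t_k|\le5\cdot2^k\}}J\lesssim2^{-k}t_k^{-p}. \tag{4.1}$$
Fix these numbers. They satisfy $2\le t_{k+1}/t_k\le8$.

Call a disc $B=B(x,r)$, with $x\in\overline{\mathbb D}$ and $r\le1$, *$k$-admissible* if
$$R(x,2r)\le r\,e^{(t_k+2^k)/2}\qquad\text{and}\qquad|f(B)|\ge e^{t_k-2^k}|B|. \tag{4.2}$$

**Proposition 4.1.** *Suppose that $B_i$ is $k_i$-admissible for each $i$, and that the discs $2B_i$ are pairwise disjoint. Then*
$$\sum_i t_{k_i}^p\,|f(B_i)|\le C.$$

The area estimate would bound the contribution of each level $k$ by a constant. Here one constant bounds the sum over all levels.

*Proof.* We may assume that the family is finite. Write $B_i=B(x_i,r_i)$. Choose Lipschitz functions with $\mathbf 1_{B_i}\le\varphi_i\le\mathbf 1_{2B_i}$ and $|\nabla\varphi_i|\le1/r_i$. For $k\ge5$ put
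$$w_k=\varphi-\sum_{k_i\le k}\varphi_i,\qquad u_k=\varphi f-\sum_{k_i\le k}\varphi_i\,(f-f(x_i)).$$

Let $k\ge6$. The gradients of the cutoffs live on disjoint sets. So the first condition in (4.2) gives $Du_k=w_kDf+Y_k$ with $|Y_k|\le e^{(t_k+2^k)/2}$.

Put $s_k=t_k+4\cdot2^k$. Then $s_k-\sqrt{s_k}\ge t_k+2^k$, and Lemma 3.1 gives
$$\Psi(s_{k+1})\mathcal E_{w_k}(s_{k+1})\le\Psi(s_k)\mathcal E_{w_k}(s_k)+C4^{-k}. \tag{4.3}$$

Let $V_k=\bigcup_{k_i=k}B_i$ and $V_k^+=V_k\cap\{|Df|^2\ge4e^{s_k}\}$. We have $w_k\le w_{k-1}$ everywhere, while $w_{k-1}=1$ and $w_k=0$ on $V_k$. Hence
$$\mathcal E_{w_k}(s_k)\le\mathcal E_{w_{k-1}}(s_k)-\tfrac14\int_{V_k^+}J .$$
Set $e_k=\Psi(s_k)\mathcal E_{w_{k-1}}(s_k)\ge0$. Then (4.3) yields
$$e_{k+1}\le e_k-\tfrac14t_k^p\int_{V_k^+}J+C4^{-k}.$$
Since $e_6\lesssim1$, summation gives $\sum_kt_k^p\int_{V_k^+}J\lesssim1$.

Each point of $V_k\setminus V_k^+$ either lies in the set in (4.1) or satisfies $J\le|Df|^2<e^{t_k-5\cdot2^k}$. By the second condition in (4.2), the latter points contribute at most $\frac12|f(V_k)|$ to $\int_{V_k}J$. Therefore
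$$|f(V_k)|\le2\int_{V_k^+}J+C2^{-k}t_k^{-p}.$$
Multiply by $t_k^p$ and sum over $k$. ∎

## 5. Proof of Theorem E

By homogeneity we may assume $\|\nu\|=1$. We may then assume that $\lambda$ exceeds any fixed constant, and in particular that $\lambda\ge64^p$.

Fix $x$ with $\Lambda(x)>\lambda$, and put $G(\rho)=\rho^2/h(f(x),\rho)$. By (1.3),
$$G(A\rho)\ge A^{2-\beta}G(\rho)\qquad(A\ge1). \tag{5.1}$$
By (F1), $R(x,2)\le8$, and $\operatorname{supp}\nu$ lies within distance $4$ of $f(x)$. The latter gives
$$G(\rho)\lesssim\rho^{2-\beta}\qquad(\rho\le8). \tag{5.2}$$

Define
$$r_k=e^{-t_k/2},\qquad R_k=R(x,10r_k),\qquad q_k=t_k^p\,G(R_k).$$
Let $k_*=k_*(p,I,\beta)\ge6$ be a large integer, to be fixed below. By (5.2), both $q_{k_*}$ and the supremum over $r\ge10r_{k_*}$ in the definition of $\Lambda(x)$ are bounded by a constant. Assume that $8^{-p}\lambda$ exceeds this constant.

Then $G(R(x,r))\ell(r)^p>\lambda$ for some $r\in(10r_{j+1},10r_j]$ with $j\ge k_*$. As $\ell(r)\le t_{j+1}\le8t_j$, we have $q_j>8^{-p}\lambda$. So there is a first $k=k(x)\ge k_*$ with
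$$q_k\le8^{-p}\lambda<q_{k+1}.$$
By (5.1), $q_{k+1}\le8^p(R_{k+1}/R_k)^{2-\beta}q_k$. Consequently
$$R_k\le8^{p/(2-\beta)}R_{k+1},\qquad q_k\ge64^{-p}\lambda\ge1. \tag{5.3}$$

Let $B_x=B(x,r_k)$. Apply (2.4) with $r=10r_{k+1}$ and $r'=r_k$. The quotient of logarithms is bounded because $t_{k+1}\ge2t_k$. Together with (5.3), this gives
$$R_k^2\lesssim|f(B_x)|. \tag{5.4}$$

We claim that $B_x$ is $k$-admissible. The first condition in (4.2) reads $R(x,2r_k)\le e^{2^{k-1}}$, and it holds because $R(x,2)\le8$. The second reads $|f(B_x)|\ge\pi e^{-2^k}$. By (5.2)–(5.4),
$$|f(B_x)|\ge c\,t_k^{-2p/(2-\beta)},$$
with $c$ independent of $k_*$. Since $t_k\le2\cdot4^k$, the second condition holds once $k_*$ is large. This fixes $k_*$.

Finally, (5.3) and (5.4) give
$$\nu(f(10B_x))\le h(f(x),R_k)=\frac{t_k^pR_k^2}{q_k}\lesssim\frac{t_k^p\,|f(B_x)|}\lambda .$$
By the $5r$-covering lemma, there are points $x_i$ such that the discs $2B_{x_i}$ are disjoint and the discs $10B_{x_i}$ cover $\{\Lambda>\lambda\}$. Sum the last estimate and apply Proposition 4.1. ∎

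## 6. Proofs of Theorems A and B

### Proof of Theorem A

We may assume $\gamma(f(E))>0$. Write $f=\phi\circ f_1$ as in (F3), and let $F=f_1(E)$ and $B=\overline B(0,2)$. By (F1), $f_1(\overline{\mathbb D})\subset B$. So $\phi$ is conformal outside $B$, and (F1) gives $\operatorname{diam}\phi(B)\le8$. By (F4), $F$ carries a measure $\nu$ with
$$\|\nu\|\gtrsim\gamma(f(E))^{4/3},\qquad\int_0^\infty\nu(B(y,\rho))^{3/2}\frac{d\rho}{\rho^2}\le1\quad(y\in F).$$
In particular, $\nu$ has no atoms.

Form $h$ with $\beta=1$. By (1.3) and Minkowski's inequality,
$$\Big(\int_0^\infty h(y,\rho)^{3/2}\frac{d\rho}{\rho^2}\Big)^{2/3}\le\int_1^\infty s^{2/3}\,\frac{ds}{s^2}=3\qquad(y\in F). \tag{6.1}$$

Let $\mu=(f_1^{-1})_*\nu$. Apply Theorem E to $f_1\in\mathcal D(2p,I')$ with $\lambda=2C_0/\|\nu\|$. Since $\Lambda$ is lower semicontinuous, $X=E\cap\{\Lambda\le\lambda\}$ is compact, and $\mu(X)\ge\|\nu\|/2$.

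Let $x\in X$ and $z\in E\setminus\{x\}$. Put $y=f_1(x)$ and $\rho=|f_1(z)-y|$. Then $\rho\le R(x,|z-x|)$, with $R$ formed from $f_1$. The function $h(y,s)$ increases in $s$, while $h(y,s)/s^2$ decreases. Hence
$$\ell(|z-x|)^p\le\lambda^{1/2}\,\frac{h(y,\rho)^{1/2}}\rho\le\lambda^{1/2}\int_\rho^\infty h(y,s)^{1/2}\frac{ds}{s^2}.$$
Integrating in $z$ and using (6.1), we get
$$\int\ell(|z-x|)^p\,d\mu(z)\le\lambda^{1/2}\int_0^\infty\nu(B(y,s))\,h(y,s)^{1/2}\frac{ds}{s^2}\le3^{3/2}\lambda^{1/2}.$$
So the probability measure $\mu|_X/\mu(X)$ has energy at most
$$C\lambda^{1/2}/\|\nu\|\lesssim\|\nu\|^{-3/2}\lesssim\gamma(f(E))^{-2}.$$
This proves the inequality.

For removability, let $\operatorname{Cap}_p(E)=0$. Let $u$ be a bounded mapping of finite distortion with $e^{pK_u}\in L^1(V\setminus E)$, where $V$ is a bounded open neighbourhood of $E$. After a similarity we may assume $V\subset\mathbb D$.

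Extend the Beltrami coefficient of $u$ by zero outside $V\setminus E$, and let $f$ be given by (F2). Then $u=G\circ f$, with $G$ bounded and holomorphic on $f(V)\setminus f(E)$. Since $\gamma(f(E))=0$, the function $G$ extends holomorphically to $f(V)$. The map $G\circ f$ is the required extension. ∎

### Proof of Theorem B(i)

We choose $\nu$ as in [To]. The measure $H^\alpha(f(E))$ is the supremum of $H^\alpha(F)$ over the compact sets $F\subset f(E)$ of finite measure [Ma, Ch. 8]. Fix such an $F$ of positive measure. Put
$$\nu=H^\alpha|_F,\qquad\mu=(f^{-1})_*\nu,\qquad\beta=1+\alpha/2.$$

By the upper density theorem [Ma, Thm 6.2], $\limsup_{\rho\to0}\nu(B(y,\rho))/\rho^\alpha\le4$ for $\nu$-a.e. $y$. Since $\beta>\alpha$, (1.3) gives $h(y,\rho)\le C\rho^\alpha+C(y,\nu)\rho^\beta$ at such points. Thus $h(y,\rho)\le2C\rho^\alpha$ for all sufficiently small $\rho$, with $C$ depending only on $\alpha$.

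Take $\lambda=2C_0/\|\nu\|$ in Theorem E. For $x$ in a set of $\mu$-measure at least $\|\nu\|/2$, and all sufficiently small $r$, we obtain
$$R(x,r)^2\ell(r)^p\lesssim\lambda R(x,r)^\alpha .$$
Hence
$$\mu(\overline B(x,r))\le h\big(f(x),R(x,r)\big)\lesssim R(x,r)^\alpha\lesssim\lambda^{\alpha/(2-\alpha)}g_\alpha(r).$$
Apply the mass distribution principle to the set where this holds for all $r<1/j$, and let $j\to\infty$. We get $\|\nu\|\lesssim\lambda^{\alpha/(2-\alpha)}H^{g_\alpha}(E)$, that is,
$$H^\alpha(F)^{2/(2-\alpha)}\lesssim H^{g_\alpha}(E).$$
Take the supremum over $F$. ∎

### Proof of Theorem B(ii)

We begin with a covering estimate of the kind used in [KZZ] and [Ra]. Let $B=B(x,r)$ and $a\ge|f(2B)|$, with $r$ and $a$ small. Then
$$H^\omega_\delta(f(B))\lesssim a\Big(\log\frac1a+\log\log\frac1r\Big)^p\qquad(\delta\ge2\sqrt a). \tag{6.2}$$

To see this, note that by (2.3) some curve $\Gamma=f(\partial B(x,s))$ with $r<s<2r$ has length at most
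$$r^{-1}\int_{2B}|Df|\lesssim\big(a\log(1/r)\big)^{1/2}.$$
Consider a grid of squares of side $(a/\log(1/r))^{1/2}$. A square that meets $f(B)$ either meets $\Gamma$ or lies in $f(2B)$. There are $O(\log(1/r))$ squares of each kind, and (6.2) follows.

Fix $d<d'<2$. Let $E_1$ be the set of $x\in E$ such that $|f(B(x,r))|\le\pi r^{d'}$ for all sufficiently small $r$. For small discs centred at such a point, (6.2) gives the bound $Cr^{d'}\log^p(1/r)$. Split $E_1$ into countably many sets on which the smallness threshold is uniform. Since $\dim_HE<d'$, it follows that $H^\omega(f(E_1))=0$.

Now fix $\delta>0$ and $x\in E\setminus E_1$. There are arbitrarily small $r$ with $|f(B(x,r))|>\pi r^{d'}$. Given such an $r$, let $k=k(x)$ be the largest index with $t_k\le(2-d')\log(1/r)$. We can make $k$ as large as we wish, and
$$\log(1/r)\le\frac{8t_k}{2-d'},\qquad|f(B(x,r))|\ge e^{t_k}|B(x,r)|. \tag{6.3}$$

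Let $B_x=B(x,r_x)$ be the largest disc centred at $x$ with $|f(B_x)|\ge e^{t_k}|B_x|$. It exists by (F1), and $r\le r_x\lesssim e^{-t_k/2}$. By continuity and maximality,
$$|f(B_x)|=e^{t_k}|B_x|,\qquad|f(AB_x)|\le A^2|f(B_x)|\quad(A\ge1).$$
By (2.4) with radii $2r_x$ and $4r_x$, and by (6.3),
$$R(x,2r_x)\lesssim r_xe^{t_k/2}\,\frac{t_k}{2-d'}.$$
So $B_x$ is $k$-admissible when $k$ is large.

Apply (6.2) to $10B_x$ with $a=400|f(B_x)|\ge r^{d'}$. This $a$ tends to zero as $k\to\infty$. By (6.3), $\log(1/a)\le 8d't_k/(2-d')$, and the double logarithm in (6.2) is $o(t_k)$. So for large $k$,
$$H^\omega_\delta(f(10B_x))\le C\Big(\frac{d'}{2-d'}\Big)^pt_k^p\,|f(B_x)|,$$
with $C$ independent of $d'$.

The $5r$-covering lemma and Proposition 4.1 now give
$$H^\omega_\delta(f(E\setminus E_1))\le C\Big(\frac{d'}{2-d'}\Big)^p.$$
Let $\delta\to0$, and then $d'\downarrow d$. ∎

## 7. Proof of Theorem D

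We adapt the disc-packing construction of Uriarte-Tuero [Ur] (see also [TU]) to unbounded distortion. In this section, implied constants depend only on $p$ and $\alpha$.

### The construction

For each $n\ge1$ there is $C_n$ with the following property. For every small $b>0$, the disc $\mathbb D$ contains finitely many disjoint closed discs whose relative areas lie in $[b/C_n,b]$ and sum to at least $1-2^{-n-1}$. To obtain them, fix a nearly full finite packing of a square by discs. Then copy it into each grid square of side $\sqrt b$ contained in $\mathbb D$.

At step $n$ we use such a packing with $b=m_n/m_{n-1}$, where $m_0=1$ and the $m_n$ are chosen below. Put $Q_n=C_1\cdots C_n$.

Let $\kappa(s)=(s-\sqrt s)/p$. Fix $S_0=S_0(p)\ge4$ with $\kappa(S_0)\ge1$, and put
$$\eta(s)=\exp\Big(-\int_{S_0}^s\frac{d\tau}{\kappa(\tau)}\Big)=\Big(\frac{\sqrt{S_0}-1}{\sqrt s-1}\Big)^{2p}\approx s^{-p}\qquad(s\ge S_0).$$
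We will choose $S_0<S_1<\cdots$, with $m_n$ a function of $S_n$ that tends to zero as $S_n\to\infty$. We always take $S_n$ so large that the $n$-th packing exists and $\eta(S_n)\le\eta(S_{n-1})/16$.

Start with $f_0=\mathrm{id}$ and the single disc $\overline{\mathbb D}$ of generation $0$. At step $n$, place a scaled copy of the $n$-th packing in every disc of generation $n-1$. In each packing disc $\overline B(c,r)$, define a radial homeomorphism $\psi_n$ as follows.

* For $S_{n-1}\le s\le S_n$, it sends the circle about $c$ of radius $re^{-(s-S_{n-1})/2}$ to the concentric circle of radius $r(\eta(s)/\eta(S_{n-1}))^{1/2}$.
* On the remaining inner disc it is a dilation about $c$. The inner discs form generation $n$.

Let $\psi_n$ be the identity elsewhere, and put $f_n=f_{n-1}\circ\psi_n$. Then $f_n$ is a similarity on each disc $B_v$ of generation $n$.

Let $m(v)\in[m_n/Q_n,m_n]$ be the product of the relative areas of the $n$ packing discs leading to $B_v$. The sum of $m(v)$ over generation $n$ lies in $[\frac12,1]$. With $D_v=f_n(B_v)$, we have
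$$\operatorname{rad}(B_v)^2=m(v)\,e^{S_0-S_n},\qquad\operatorname{rad}(D_v)^2=m(v)\,\eta(S_n). \tag{7.1}$$

On the circles with parameter $s$ the distortion equals $\kappa(s)$, and elsewhere it equals $1$. So
$$\int_{\mathbb D}e^{pK_{f_n}}\le\pi e^p+\pi\int_{S_0}^\infty e^{p\kappa(s)}e^{S_0-s}\,ds=:I(p)<\infty .$$

Let $E$ be the intersection over $n$ of the unions of the discs of generation $n$. Then $|E|=0$. The radii in (7.1) tend to zero, so $f_n$ converges uniformly to a homeomorphism $f$ with $f(B_v)=D_v$. By (2.1), $Df_n$ is bounded in $L^{3/2}_{\rm loc}$. Near each point outside $E$, we have $f=f_n$ for large $n$. Hence $f\in\mathcal D(p,I(p))$.

The union of generation $n$ has area $\approx e^{-S_n}$, and its image has area $\approx S_n^{-p}$. So the area estimate in Theorem C is sharp as well.

### A measure on the image

Let $\nu$ be the probability measure on $f(E)$ for which $\nu(D_v)$ is proportional to $m(v)$ in each generation. For $y\in f(E)$, let $\rho_n$ be the radius of the image disc of generation $n$ that contains $y$. We claim that
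$$\nu(B(y,\rho))\lesssim\rho_n^2S_n^p+\rho^2S_{n-1}^p\qquad(n\ge1,\ \rho>0). \tag{7.2}$$

The disc containing $y$ gives the first term. Each $D_v$ of generation $n$ lies in a concentric disc $P_v$, the image of its packing disc, with
$$\operatorname{rad}(P_v)=\big(m(v)\,\eta(S_{n-1})\big)^{1/2}\ge4\operatorname{rad}(D_v).$$
The discs $P_v$ are pairwise disjoint. If $D_v$ meets $B(y,\rho)$ and does not contain $y$, then $y\notin P_v$, and so $P_v\subset B(y,4\rho)$. Comparing areas gives the second term of (7.2).

### Proof of (i)

Let $q=p\alpha/(2-\alpha)$ and $m_n=4^{-n/(2-\alpha)}S_n^{-q}$. For large $S_n$, generation $n$ has at most $Q_n/m_n$ discs, each of diameter at most $e^{-S_n/2}$. By the hypothesis on $g$, we can choose $S_n$ arbitrarily large with
$$Q_n\,m_n^{-1}\,g(e^{-S_n/2})\le1/n .$$
Then $H^g(E)=0$.

By (7.1), $\rho_n^{2-\alpha}S_n^p\lesssim2^{-n}$ for all $n\ge0$. For $\rho_n\le\rho<\rho_{n-1}$, (7.2) therefore gives
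$$\frac{\nu(B(y,\rho))}{\rho^\alpha}\lesssim2^{-n}\Big[\Big(\frac{\rho_n}\rho\Big)^\alpha+\Big(\frac\rho{\rho_{n-1}}\Big)^{2-\alpha}\Big].$$
The mass distribution principle yields $H^\alpha(f(E))>0$.

If $\alpha=1$, square this estimate, integrate against $d\rho/\rho$, and sum over $n$. By (F5), $\gamma(f(E))>0$. So there is a bounded nonconstant holomorphic function $G$ on $\mathbb C\setminus f(E)$.

Suppose that $G\circ f$ extended to a mapping of finite distortion on $\mathbb C$. Since $|E|=0$, the extension would solve the Beltrami equation of $f$. By (F2), $G$ would then extend to a bounded entire function, contradicting Liouville's theorem. Hence $E$ is not $p$-removable.

### Proof of (ii)

Take $m_n=\exp(-dS_n/(2-d))$, with $S_n$ so large that $\log Q_n=o(S_n)$. By (7.1), generation $n$ has at most $Q_n/m_n$ discs, each of radius $\lesssim m_n^{1/d}$. Hence $\dim_HE\le d$.

Since $\rho_n\le m_n^{1/2}$, we have $S_n\le\frac{2(2-d)}d\,\ell(\rho_n)$ for $n\ge1$. For large $n$ and $\rho_n\le\rho<\rho_{n-1}$, (7.2) gives
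$$\nu(B(y,\rho))\lesssim\Big(\frac{2-d}d\Big)^p\big(\omega(\rho_n)+\rho^2\ell(\rho_{n-1})^p\big)\lesssim\Big(\frac{2-d}d\Big)^p\omega(\rho).$$
The mass distribution principle gives $H^\omega(f(E))\gtrsim(d/(2-d))^p$. ∎
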